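\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\bid}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} \emph{#2}\par\smallskip}

\begin{document}

\title{Demand Response and Multi-Unit Auctions with Two Offers per Bidder Have No Deterministic Truthful FPTAS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
During a grid emergency, the operator of a multi-tenant data center must meet a reduction target by buying load shedding from tenants, whose costs are private, or by burning diesel. When each tenant makes a single offer, a deterministic truthful mechanism can come within a factor $1+\eps$ of the optimal social cost in time polynomial in the input size and $1/\eps$. We prove that two offers per tenant make this impossible unless P${}={}$NP, although the underlying optimization problem still has such a scheme. The same holds for multi-unit auctions with double-minded bidders. This settles a question of Dobzinski and Nisan, who proved the impossibility for VCG-based mechanisms. We also show that, under the Exponential Time Hypothesis, the exponent $O(1/\eps)$ in the running time of their truthful approximation scheme is optimal among all deterministic truthful mechanisms. These results follow from a Roberts-type theorem for any number $N\ge 3$ of participants: a truthful mechanism with ratio $1+1/(20N)$ must optimize a fixed weighted objective exactly, apart from ties, on a family of instances rich enough to encode Subset Sum.
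\end{abstract}

\section{Introduction}

A colocation data center that takes part in emergency demand response (EDR) has to cut its draw from the grid on short notice. Its servers belong to tenants, and only the tenants know what it costs to switch them off. This paper asks whether the operator can obtain that information truthfully and turn it quickly into a near-optimal response.

\textbf{Eliciting costs from tenants.}
Chen, Ren, Ren and Wierman \cite{CRRW} proposed a supply function mechanism in which each of $N$ tenants bids one number. For convex costs they bounded the equilibrium welfare loss by a term of order $1/N$. The guarantee applies once tenants have found an equilibrium. A truthful mechanism asks less of them, since reporting true costs is optimal whatever the others do. The Vickrey--Clarke--Groves (VCG) mechanism is truthful and efficient, but it was set aside in \cite{CRRW}, partly because of the complexity of its bids. This leaves a basic question: can one mechanism be truthful, nearly efficient and fast while using simple bids?

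\textbf{Truthful mechanisms with simple bids.}
Load often comes in blocks, such as a cluster or a batch job. The natural simple bid is then a short list of offers, each naming a quantity and an amount of money. Choosing the best offers is a knapsack problem. It is NP-hard, which makes VCG intractable, but it has a fully polynomial-time approximation scheme (FPTAS).

With one offer per participant, the FPTAS can be made truthful. Briest, Krysta and V\"ocking \cite{BKV} showed this for multi-unit auctions, and J.~Chen et al.\ \cite{CYJ} did so for colocation EDR. With several offers, Dobzinski and Nisan \cite{DN1} gave a truthful auction whose running time has $1/\eps$ in the exponent. They proved that no \emph{VCG-based} FPTAS exists unless P${}={}$NP, and they suggested that the same should hold for all truthful mechanisms if good approximation could be shown to force the VCG form. They later found truthful mechanisms with ratio arbitrarily close to one that are not of that form \cite{DN2}.

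\textbf{Contributions of this paper.}
We prove the impossibility for all deterministic truthful mechanisms, in both settings.

First, we show that a truthful mechanism with ratio $1+1/(20N)$ has no room to approximate on instances in which all tenants have comparable stakes. There are fixed weights, one per tenant, such that on these instances it optimizes the weighted objective exactly, apart from ties (Theorems \ref{thm:char} and \ref{thm:char2}). We do not assume scalability, continuity, anonymity, individual rationality, or that all units are allocated.

Second, we deduce that there is no deterministic truthful FPTAS unless P${}={}$NP, even with two offers per participant (Theorems \ref{thm:hard} and \ref{thm:hard2}). Thus the single-offer schemes of \cite{BKV,CYJ} cannot be extended by even one offer. Moreover, the relative loss of a polynomial-time truthful mechanism cannot decay like any fixed power of $1/N$.

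Third, we show that under the Exponential Time Hypothesis (ETH) no truthful scheme for lists of arbitrary length runs in time $f(1/\eps)\,n^{o(1/\eps)}$, where $n$ is the input length. For multi-unit auctions this matches the upper bound $n^{O(1/\eps)}$ of \cite{DN1}.

For any fixed number of participants, VCG runs in polynomial time on lists of offers. A lower bound must therefore control many participants at once. The difficulty is that one participant's bid can affect the others without changing its own allocation, and truthfulness does not directly limit such influence. We work with instances where a change between the outcomes that matter is visible to everyone.

\section{Problem Formulation}

We use the mandatory EDR setting of \cite{CRRW}, with energy measured in discrete units. The operator receives a target $\delta$, a positive integer written in binary. Diesel generation costs $\alpha>0$ per unit, where $\alpha$ is rational. Tenant $i\in\{1,\dots,N\}$ incurs a private cost $c_i(s_i)$ when it sheds $s_i\in\{0,\dots,\delta\}$ units. In place of convexity we assume that costs are given by lists.

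\begin{assumption}\label{asn:offers}
A tenant's type is a list of at most $k$ offers $(q,u)$, with quantity $q\in\{1,\dots,\delta\}$ and rational amount $u\ge0$. Its cost is $c_i(0)=0$ and, for $s\ge1$,
\[
c_i(s)=\min\{u:(q,u)\text{ is in the list and }q\ge s\},
\]
where $\min\emptyset=\infty$. Every such list is an admissible bid.
\end{assumption}

The benchmark is the social cost minimization problem
\[
\mathsf{SCM}:\qquad \min\ \alpha y+\sum_i c_i(s_i)\qquad\text{s.t.}\qquad y+\sum_i s_i\ge\delta,\quad y\ge0 ,
\]
whose value we denote by $\OPT$. We let the operator exceed the target. This does not change $\OPT$, and our results apply in particular to mechanisms that meet the target with equality.

\begin{definition}
For given $N,\delta,\alpha$, a \emph{mechanism} deterministically maps the bids to quantities and real payments, and covers any shortfall with diesel. It is \emph{truthful} if bidding its true list maximizes each tenant's payment minus cost, for all bids of the others. It has \emph{ratio} $1+\eps$ if its social cost is always at most $(1+\eps)\OPT$.
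\end{definition}

A \emph{truthful approximation scheme} is an algorithm that, for every $\eps,N,\delta,\alpha$, computes the quantities of a truthful mechanism with ratio $1+\eps$. It is a \emph{truthful FPTAS} if its running time is polynomial in $1/\eps$ and the input length $n$. We do not require it to compute the payments.

Without incentives, $\mathsf{SCM}$ has an FPTAS by the usual method. Guess the largest amount $C$ among the offers used in an optimal solution, and discard all dearer offers. The case $C=0$ is trivial. Otherwise, round amounts to multiples of $\eps C/N$, and use dynamic programming to find the largest quantity available at each rounded total. After adding diesel, the best candidate costs at most $\OPT+\eps C\le(1+\eps)\OPT$.

\section{Efficiency Analysis of Truthful Mechanisms for Mandatory EDR}

We first describe what a nearly efficient truthful mechanism must do, and then use the description to bound its efficiency. The proofs are in the appendix.

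\subsection{Mechanism Characterization}

The characterization concerns instances in which every tenant is needed and all tenants have costs of similar size.

\begin{definition}\label{def:bal}
An instance is \emph{balanced at scale $L>0$} if:
\begin{enumerate}
\item[(i)] every tenant makes at least one offer, all amounts lie in $(L,2L)$, and any two amounts of the same tenant differ by at most $L/(2N)$;
\item[(ii)] every offered quantity is less than $\delta/(N-1)$, the tenants together can shed $\delta$ at finite cost, and $\alpha\ge4NL$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:char}
Suppose that Assumption \ref{asn:offers} holds with $k\ge2$, that $N\ge3$, and that $\delta\ge2N^2$. For every truthful mechanism with ratio $1+1/(20N)$ there are weights $w_1,\dots,w_N\in[4/5,6/5]$ with the following property. On every balanced instance, at any scale, no diesel is used and each tenant is assigned the quantity that it has in some optimal solution of
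\begin{equation}\label{eq:weighted}
\min\ \sum_i w_ic_i(s_i)\qquad\text{s.t.}\qquad\sum_i s_i\ge\delta .
\end{equation}
In particular, if all optimal solutions have the same cost vector $(c_i(s_i))_i$, the mechanism solves \eqref{eq:weighted} exactly.
\end{theorem}

The hypothesis tolerates a relative error of order $1/N$, but the conclusion tolerates none. The mechanism must distinguish between solutions whose weighted costs differ by an exponentially small amount.

The proof lets tenants make one extra offer, to meet the whole target alone. The approximation guarantee then leaves two kinds of outcome: everybody sheds load, or one tenant does everything. When two tenants make the extra offer, three outcomes meet, and truthfulness forces the boundaries between them to be straight. Each pair of tenants thereby acquires an exchange rate. We show that these rates depend on neither the other tenants' amounts, nor the offered quantities, nor the scale. Finally, the threshold at which a tenant takes over the whole target turns out to encode the exact weighted optimum for the remaining tenants.

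\subsection{Bounding Efficiency Loss}

That threshold can be located by binary search, and so can the weights. A fast mechanism would therefore solve knapsack problems exactly.

\begin{theorem}\label{thm:hard}
The following hold for $\mathsf{SCM}$.
\begin{enumerate}
\item[(a)] Unless P${}={}$NP, there is no truthful FPTAS, even for $k=2$. Moreover, for no fixed $\gamma>0$ is there a polynomial-time truthful mechanism for $k=2$ with ratio $1+N^{-\gamma}$.
\item[(b)] Under ETH, no truthful approximation scheme for $k=2$ runs in time $2^{o(1/\eps)}\,\mathrm{poly}(n)$.
\item[(c)] Under ETH, no truthful approximation scheme for lists of arbitrary length runs in time $f(1/\eps)\,n^{o(1/\eps)}$, for any function $f$.
\end{enumerate}
\end{theorem}

\subsection{Discussion}

Any two of the three requirements can be met together. VCG is truthful and efficient, the rounding algorithm is fast and nearly efficient, and running on diesel alone is fast and truthful. Theorem \ref{thm:hard} shows that the three conflict as soon as a bid consists of four numbers.

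The theorem is a worst-case statement about \emph{relative} loss, the measure used in \cite{JT,ZRWL,CYJ}. An additive loss of $\eps\alpha\delta$, the form of guarantee in \cite{CRRW}, can be achieved truthfully in fully polynomial time by running VCG over multiples of $\lceil\eps\delta/N\rceil$. That mechanism covers its rounding errors with diesel. Our hard instances are ones in which diesel is too expensive for this. The proof also uses the fact that the mechanism accepts all rational amounts, so that it has no advance knowledge of the scale of the costs.

\section{Efficiency Analysis of Truthful Multi-Unit Auctions}

An operator could instead ration a limited power budget by selling it to the tenants. This is the classical multi-unit auction, and the same analysis applies.

\subsection{Problem Formulation}

There are $\delta$ identical units and $N$ bidders. A bid is again a list of at most $k$ offers $(q,u)$ with rational amounts. It now describes the \emph{$k$-minded} valuation
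\[
v_i(s)=\max\{u:(q,u)\text{ is in the list and }q\le s\},\qquad\max\emptyset=0 .
\]
A mechanism chooses quantities with $\sum_is_i\le\delta$, and may leave units unsold. Each bidder maximizes value minus payment. The mechanism has ratio $1+\eps$ if the maximum welfare $\OPT$ is always at most $(1+\eps)\sum_iv_i(s_i)$.

An instance is \emph{balanced at scale $L$} if condition (i) of Definition \ref{def:bal} holds, all offered quantities are less than $\delta$, and it is possible to grant one offer of every bidder simultaneously.

\subsection{Mechanism Characterization}

\begin{theorem}\label{thm:char2}
Let $k\ge2$, $N\ge3$ and $\delta\ge2N^2$. For every truthful multi-unit auction with ratio $1+1/(20N)$ there are weights $w_1,\dots,w_N\in[4/5,6/5]$ such that, on every balanced instance, each bidder receives the quantity that it has in some maximizer of $\sum_iw_iv_i(s_i)$ subject to $\sum_is_i\le\delta$.
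\end{theorem}

The theorem makes no claim about unbalanced instances. For two bidders, the Triage auctions of \cite{DN2} show that a ratio close to one need not make a mechanism a weighted optimizer everywhere.

\subsection{Bounding Efficiency Loss}

\begin{theorem}\label{thm:hard2}
Statements (a), (b) and (c) of Theorem \ref{thm:hard} hold for multi-unit auctions. In particular, unless P${}={}$NP, there is no deterministic truthful FPTAS for double-minded bidders.
\end{theorem}

For each positive integer $t$, the truthful mechanism of \cite{DN1} has ratio $1+1/t$ and runs in time $(Nk)^t\,\mathrm{poly}(n)$. By part (c), its exponent is optimal up to a constant factor under ETH. Table \ref{tab:summary} summarizes the picture.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}\hline
Requirement & One offer & Two or more offers\\ \hline
No incentive constraint & FPTAS & FPTAS\\ \hline
Truthful in expectation & FPTAS & FPTAS \cite{DD}\\ \hline
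Deterministic and truthful & FPTAS \cite{BKV} & Time $n^{O(1/\eps)}$ \cite{DN1}; no FPTAS (Theorem \ref{thm:hard2})\\ \hline
\end{tabular}
\caption{Approximation schemes for multi-unit auctions with lists of offers, assuming P${}\ne{}$NP.}
\label{tab:summary}
\end{table}

\section{Related Work}

This work connects market design for demand response with the study of computational limits on truthful mechanisms.

In colocation demand response, the mechanism of \cite{CRRW} adapts the parameterized supply functions of Johari and Tsitsiklis \cite{JT}. Both papers study equilibria under convex costs, so our results do not conflict with theirs. On the truthful side, Zhang et al.\ \cite{ZRWL} gave a randomized auction with ratio 2, and J.~Chen et al.\ \cite{CYJ} gave a deterministic FPTAS. In both, a tenant submits one offer.

In mechanism design, Roberts \cite{Rob} proved that on unrestricted domains every truthful mechanism with at least three outcomes maximizes an affine function of the valuations. Versions for auctions have relied on further hypotheses, such as independence of irrelevant alternatives, or two bidders who always receive all the units \cite{LMN,DS}. The closest results to ours are the two of Dobzinski and Nisan. Proposition 4.3 of \cite{DN1} rules out an FPTAS among algorithms that optimize exactly over a fixed range of allocations. The later paper \cite{DN2} characterizes scalable two-bidder, two-item mechanisms with ratio below 2, and derives lower bounds for valuations given by black boxes or circuits. Those bounds do not apply to lists of offers, where the two-bidder problem is easy.

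We borrow several ideas from \cite{DN2}: studying prices, using the approximation guarantee inside the characterization, and probing the mechanism with two-step valuations. Deriving linearity from the meeting of three outcomes is familiar from two-player characterizations \cite{LMN,DS,CKV}, and our parameterization of monotone graphs is Minty's \cite{Min}. What is new here is the passage to many participants without additional axioms, and the resulting formula for a participant's prices in terms of an exact knapsack optimum.

Computational hardness of truthfulness is also known for public projects \cite{PSS} and for combinatorial auctions with succinct submodular valuations \cite{DV}. Those results use complex individual valuations. Here each participant has two offers, and the hardness comes from coordinating the participants. For multi-unit auctions, randomization avoids our lower bound: Dobzinski and Dughmi \cite{DD} give an FPTAS that is truthful in expectation.

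\section{Conclusion}

A deterministic truthful mechanism whose loss is a small fraction of one participant's stake must optimize exactly on balanced instances. Consequently, unless P${}={}$NP, neither colocation demand response nor multi-unit auctions admit a deterministic truthful FPTAS with two offers per participant. For auctions, the known approximation scheme has the optimal order of exponent under ETH. For social cost, we leave open whether a truthful mechanism with ratio $1+\eps$ can run in polynomial time for each fixed $\eps$.

\appendix

\subsection{Common Notation}

We treat both settings together and call all participants tenants. Fix $N\ge3$ and a truthful mechanism with ratio $1+\eps$, where $\eps=1/(20N)$.

\begin{itemize}
\item For EDR, put $\sigma=-1$, $v_i=-c_i$ and $R=\{q\in\mathbb Z:1\le q<\delta/(N-1)\}$. A \emph{scale} is any $L\in(0,\alpha/(4N)]$.
\item For auctions, put $\sigma=1$ and $R=\{1,\dots,\delta-1\}$. A scale is any $L>0$.
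\end{itemize}

For $q,r\in R$, write $q\succeq r$ if $\sigma q\ge\sigma r$. Then $q\succeq r$ implies $v_i(q)\ge v_i(r)$. Call $\mathbf r\in R^N$ \emph{feasible} if $\sigma(\sum_ir_i-\delta)\le0$. Lowering a coordinate in the order $\succeq$ preserves feasibility.

\emph{Bids.} Fix a scale $L$ and let $I_L=\{x\in\mathbb Q:L<\sigma x<2L\}$. A bid is \emph{balanced} if its quantities lie in $R$ and it satisfies condition (i) of Definition \ref{def:bal}. For $r\in R$ and $x\in I_L$, let $\bid{r,x}$ be the balanced bid with the single offer $(r,\sigma x)$. For rational $T$ with $\sigma T>2L$, the \emph{extended} bid $\bid{r,x,T}$ consists of the offers $(r,\sigma x)$ and $(\delta,\sigma T)$.

A quantity $q\in R$ is \emph{acceptable} for a bid if $q\succeq r$ for some offered quantity $r\in R$. Acceptable quantities have values in $I_L$. Under $\bid{r,x,T}$, every acceptable quantity has value $x$, and $\delta$ has value $T$.

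\emph{Outcomes.} A \emph{shared} outcome is a feasible vector in which every tenant has an acceptable quantity. The outcome $A_i$ assigns $\delta$ to tenant $i$ and $0$ to the others. A profile is \emph{regular} if each bid is balanced or extended, at the same scale, and a shared outcome exists. Balanced instances are regular profiles.

\emph{Consequences of truthfulness.} Fix the bids of all tenants but $i$. The mechanism never assigns a quantity of infinite declared cost. Hence two bids of $i$ that obtain the same quantity $q$ incur the same net charge $P(q)$. Set $P(q)=\infty$ if no bid obtains $q$. The quantity assigned to $i$ maximizes $v_i(q)-P(q)$.

If $i$ obtains $q$ with valuation $v$ and $q'$ with valuation $v'$, and the four values below are finite, adding the two incentive constraints gives
\begin{equation}\label{eq:W}
v'(q')-v(q')\ \ge\ v'(q)-v(q).
\end{equation}
For $r\in R$ define
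\[
\bar P(r)=\min\{P(q):q\in R,\ q\succeq r\},\qquad D_i(r)=P(\delta)-\bar P(r),
\]
the latter when both terms are finite. These numbers depend only on $r$ and the other tenants' bids. When $i$ bids $\bid{r,x,T}$,
\begin{equation}\label{eq:D}
i\text{ obtains }\delta\ \Rightarrow\ T-x\ge D_i(r),\qquad
i\text{ obtains an acceptable quantity}\ \Rightarrow\ T-x\le D_i(r).
\end{equation}

\subsection{Proof of Theorems \ref{thm:char} and \ref{thm:char2}}

Steps 1--5 determine $D_i$ when every other tenant makes a single offer. Step 6 extends the formula to balanced bids, and Step 7 derives the allocation from it.

\step{1}{On a regular profile, the outcome is either shared or $A_i$ for a tenant $i$ with an extended bid.}

For EDR, the existence of a shared outcome gives $\OPT<2NL$. The mechanism's cost is therefore less than $\OPT+L/10<\alpha$, so it uses no diesel. Suppose that a tenant $i$ with bid $\bid{r,x,T}$ sheds more than $r$. Its cost is then $|T|$, which is the whole cost of $A_i$ and so at least $\OPT$. Any other tenant shedding load would add more than $L$, so the outcome is $A_i$. If there is no such tenant, each quantity is zero or acceptable. Any $N-1$ elements of $R$ sum to less than $\delta$, so none is zero and the outcome is shared.

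For auctions, suppose that no tenant with an extended bid receives $\delta$. The welfare is then less than $2NL$, and hence within $L/10$ of $\OPT$. Let $\mathbf r$ be a shared outcome. Each tenant $i$ obtains value at most $v_i(r_i)+L/(2N)$. If some tenant obtained value zero, the welfare would be at most $\sum_iv_i(r_i)-L+L/2\le\OPT-L/2$, a contradiction. So all values are positive and the outcome is shared.

\step{2}{Let $\mathbf r$ be feasible and $\mathbf x\in I_L^N$. When each $h\ne i$ bids $\bid{r_h,x_h}$, the number $F_i^{\mathbf r}(\mathbf x_{-i}):=D_i(r_i)$ is well defined and satisfies
\begin{equation}\label{eq:approx}
\Big|F_i^{\mathbf r}(\mathbf x_{-i})-\sum_{h\ne i}x_h\Big|\le \frac L{10}.
\end{equation}
If $i$ bids $\bid{r_i,x_i,T}$, the outcome is $A_i$ when $T-x_i>F_i^{\mathbf r}$ and shared when $T-x_i<F_i^{\mathbf r}$. The function $F_i^{\mathbf r}$ is nondecreasing in each variable.}

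By Step 1, the outcome is either shared, with total value $\sum_hx_h$, or $A_i$, with total value $T$. Since $\eps|\sum_hx_h|<L/10$, the ratio forces $A_i$ when $T>\sum_hx_h+L/10$, and forces a shared outcome when $T<\sum_hx_h-L/10$. Because $\sigma\sum_hx_h>3L$, every rational $T$ within $L$ of $\sum_hx_h$ is allowed in an extended bid. Thus both cases occur, and $D_i(r_i)$ is well defined. Now \eqref{eq:D} gives the threshold property and \eqref{eq:approx}.

Suppose that raising $x_j$ lowered $F_i^{\mathbf r}$. Choose $T-x_i$ strictly between the two thresholds. Tenant $j$ would move from an acceptable quantity to $0$ when its value for acceptable quantities rises, contradicting \eqref{eq:W}.

\medskip
For the next step, fix $i\ne j$ and values $x_h\in I_L$ for $h\notin\{i,j\}$. Given a feasible $\mathbf r$, let $F(b)$ be $F_i^{\mathbf r}$ as a function of $x_j=b$, and let $G(a)$ be $F_j^{\mathbf r}$ as a function of $x_i=a$. Form their completed graphs
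\[
\Gamma_F=\{(f,b):F(b-)\le f\le F(b+)\},\qquad
\Gamma_G=\{(a,g):G(a-)\le g\le G(a+)\}.
\]
Here $a$ and $b$ range over the real open interval with endpoints $\sigma L$ and $2\sigma L$, and one-sided limits are taken along rationals. Let $Z^{\mathbf r}=\Gamma_F+\Gamma_G$ be the set of all sums $(a+f,b+g)$. A \emph{chain} is a subset of $\mathbb R^2$ in which any two points are comparable coordinatewise. Two points of a chain with the same coordinate sum are equal.

\step{3}{If feasible vectors $\mathbf r$ and $\mathbf r'$ agree outside coordinate $j$, then $Z^{\mathbf r}\cup Z^{\mathbf r'}$ is a chain. This includes the case $\mathbf r=\mathbf r'$.}

Throughout this step, each $h\notin\{i,j\}$ bids $\bid{r_h,x_h}$. Say that $i$ \emph{wins} the pair $(U,V)$ under $\mathbf r$ if, for some $a,b\in I_L$, the bids $\bid{r_i,a,U}$ and $\bid{r_j,b,V}$ produce $A_i$. Say that $j$ wins it if some such bids produce $A_j$.

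We first show that each point $(a+f,b+g)$ of $Z^{\mathbf r}$ is a limit of pairs won by $i$. Choose rationals $a_1>a_2>a$ close to $a$, and $b_1<b_2<b$ close to $b$. Then $F(b_2)\le f$ and $G(a_2)\ge g$. Choose a rational $U$ slightly above $a_1+f$ and a rational $V$ slightly below $b_1+g$. By \eqref{eq:approx}, we have $\sigma U,\sigma V>2L$. Consider the bids $\bid{r_i,a_1,U}$ and $\bid{r_j,b_1,V}$.
\begin{itemize}
\item If $j$ bid $\bid{r_j,b_2}$ instead, it would obtain $0$, because $U-a_1>F(b_2)$. Since $b_1<b_2$, \eqref{eq:W} shows that its actual bid does not obtain an acceptable quantity. So the outcome is not shared.
\item If $i$ bid $\bid{r_i,a_2}$ instead, it would obtain an acceptable quantity, because $V-b_1<G(a_2)$. Since $a_1>a_2$, \eqref{eq:W} shows that its actual bid does not obtain $0$. So the outcome is not $A_j$.
\end{itemize}
By Step 1 the outcome is $A_i$. Symmetrically, each point of $Z^{\mathbf r}$ is a limit of pairs won by $j$. The same holds for $\mathbf r'$.

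If the union is not a chain, there are therefore a pair $(U,V)$ won by $i$ and a pair $(U',V')$ won by $j$, each under $\mathbf r$ or $\mathbf r'$, with $U<U'$ and $V>V'$. Let $(a,b)$ and $(a',b')$ be the values in the two witnessing profiles. Choose $a'',b''\in I_L$ and rationals $U'',V''$ with
\[
a''<\min(a,a'),\qquad b''<\min(b,b'),\qquad U<U''<U',\qquad V'<V''<V .
\]
Let $r_j''$ be the $\succeq$-larger of $r_j$ and $r_j'$. A quantity acceptable for $r_j''$ is then acceptable for both. Consider the target bids $\bid{r_i,a'',U''}$ and $\bid{r_j'',b'',V''}$. All profiles below are regular, because their quantity vectors are $\mathbf r$ or $\mathbf r'$.

Start from the profile won by $i$, and switch $i$ to its target bid. Its value for $\delta$ rises and its value for acceptable quantities falls. By \eqref{eq:W} and Step 1, it keeps $\delta$. Next switch $j$ to its target bid. Its values for $\delta$ and for all quantities that are now acceptable fall, so it keeps $0$. The target profile thus has outcome $A_i$. Starting from the profile won by $j$, and switching first $j$ and then $i$, the same argument gives outcome $A_j$. This is a contradiction.

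\step{4}{For each feasible $\mathbf r$ there are constants $w_{ij}^{\mathbf r}\in[4/5,6/5]$, independent of the scale, such that $w_{ij}^{\mathbf r}w_{ji}^{\mathbf r}=1$ and $F_i^{\mathbf r}(\mathbf x_{-i})=\sum_{j\ne i}w_{ij}^{\mathbf r}x_j$.}

Keep the notation of Step 3. Since $F$ is nondecreasing and its jumps have been filled in, the coordinate sum maps $\Gamma_F$ bijectively onto an open interval, with a continuous inverse $\phi$. The same is true of $\Gamma_G$.

Take $p,p'\in\Gamma_F$ and $z,z'\in\Gamma_G$ such that $p'-p$ and $z'-z$ have the same coordinate sum. The points $p'+z$ and $p+z'$ lie in the chain $Z^{\mathbf r}$ and have the same coordinate sum, so $p'-p=z'-z$. Hence, for every sufficiently small $\Delta>0$, all chords of the two graphs with coordinate sum $\Delta$ are the same vector. In particular,
\[
\phi(\tau+\Delta)-\phi(\tau)=\phi(\tau)-\phi(\tau-\Delta)
\]
whenever these points are defined. By continuity $\Gamma_F$ is a straight segment, and $\Gamma_G$ is a parallel one. The second coordinate varies along $\Gamma_F$ and the first varies along $\Gamma_G$, so their common direction is $(w,1)$ with $0<w<\infty$. Thus $F$ is affine with slope $w$, and $G$ is affine with slope $1/w$.

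This holds for every pair $i,j$ and every choice of the other values. So each $F_i^{\mathbf r}$ is affine in each variable separately. By interpolating at two points in each coordinate, it agrees with a real polynomial on $I_L^{N-1}$. These polynomials satisfy
\[
\frac{\partial F_i^{\mathbf r}}{\partial x_j}\cdot\frac{\partial F_j^{\mathbf r}}{\partial x_i}=1
\]
at all rational points of a box, and hence identically. Two polynomials with product $1$ are constant. Therefore $F_i^{\mathbf r}=\beta_i^{\mathbf r}+\sum_{j\ne i}w_{ij}^{\mathbf r}x_j$ on $I_L^{N-1}$, with $w_{ij}^{\mathbf r}w_{ji}^{\mathbf r}=1$.

The definition of $F_i^{\mathbf r}$ through charges does not involve $L$. The boxes for scales $L<L'<2L$ overlap in a smaller box, so the coefficients are the same at all scales. Letting $L\to0$ in \eqref{eq:approx} gives $\beta_i^{\mathbf r}=0$. Varying $x_j$ over an interval of length $L$ in \eqref{eq:approx} gives $|w_{ij}^{\mathbf r}-1|\le1/5$.

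\step{5}{The constants $w_{ij}^{\mathbf r}$ do not depend on $\mathbf r$.}

Let $\mathbf r$ and $\mathbf r'$ be feasible and agree outside coordinate $j$. Fix $i\ne j$ and the values $x_h$ for $h\notin\{i,j\}$. By Step 4, $Z^{\mathbf r}$ is a segment with direction $(w_{ij}^{\mathbf r},1)$. It consists of the points $(x_i+F_i^{\mathbf r},\,x_j+F_j^{\mathbf r})$, where the linear formulas are extended to real $x_i,x_j$.

By \eqref{eq:approx}, the coordinate sum of such a point is within $L/5$ of $2\sum_hx_h$. As $x_i$ and $x_j$ vary, the latter ranges over an interval of length $4L$. The same is true for $\mathbf r'$, so the two segments have a nondegenerate interval of coordinate sums in common. Their union is a chain by Step 3, so they coincide over that interval and lie on one line. Comparing directions and intercepts gives
\[
w_{ij}^{\mathbf r}=w_{ij}^{\mathbf r'}=:w,\qquad
F_i^{\mathbf r}-wF_j^{\mathbf r}=F_i^{\mathbf r'}-wF_j^{\mathbf r'} .
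\]
The first equality holds for every $i\ne j$. Taking reciprocals shows that $F_j^{\mathbf r}=F_j^{\mathbf r'}$. The second equality then gives $F_i^{\mathbf r}=F_i^{\mathbf r'}$ for every $i\ne j$.

Finally, any feasible vector stays feasible as its coordinates are lowered, one at a time, to the $\succeq$-least element of $R$. So any two feasible vectors are connected by changes of a single coordinate.

From now on we write $w_{ij}$ for these constants and set $w_{ii}=1$.

\step{6}{Let the tenants other than $i$ submit balanced bids at scale $L$. For $r_i\in R$, let $\mathcal F(r_i)$ be the set of vectors $\mathbf q_{-i}$ of acceptable quantities such that $(r_i,\mathbf q_{-i})$ is feasible. If $\mathcal F(r_i)\ne\emptyset$, then
\begin{equation}\label{eq:menu}
D_i(r_i)=\max_{\mathbf q_{-i}\in\mathcal F(r_i)}\ \sum_{j\ne i}w_{ij}v_j(q_j).
\end{equation}}

Denote the maximum by $W$, and let $i$ bid $\bid{r_i,x,T}$. The profile is regular. As long as it remains regular and the other bids remain balanced, Step 1 says that the outcome is shared or $A_i$. Each tenant's own quantity tells which of these occurs. Let $\eta>0$ be a sufficiently small rational.

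Suppose that the outcome is shared. Process the tenants $j\ne i$ in turn. If $j$ holds $q_j$ when its turn comes, replace its bid by $\bid{q_j,v_j(q_j)+\eta}$. The allocation held just before the replacement is still a shared outcome, so the new profile is regular. By \eqref{eq:W}, tenant $j$ does not move to $0$. The outcome therefore remains shared, although the quantities may change.

The final allocation is feasible and dominates $(r_i,\mathbf q_{-i})$ in the order $\succeq$, so $\mathbf q_{-i}\in\mathcal F(r_i)$. Steps 2, 4 and 5 give
\[
T-x\le\sum_{j\ne i}w_{ij}\big(v_j(q_j)+\eta\big)\le W+2N\eta .
\]
Letting $\eta\to0$ yields $T-x\le W$.

Suppose instead that the outcome is $A_i$. Let $\mathbf q_{-i}$ attain $W$, and replace the bids of the tenants $j\ne i$ in turn by $\bid{q_j,v_j(q_j)-\eta}$. All these profiles are regular. Every quantity acceptable for the new bid of $j$ has a strictly lower value than before. By \eqref{eq:W}, tenant $j$ does not move from $0$ to such a quantity, so the outcome remains $A_i$. At the end,
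\[
T-x\ge\sum_{j\ne i}w_{ij}\big(v_j(q_j)-\eta\big),
\]
and letting $\eta\to0$ yields $T-x\ge W$.

Since $\sigma(x+W)>L+\frac45(N-1)L>2L$, we may take $T-x$ arbitrarily close to $W$ on either side. Both kinds of outcome occur, and \eqref{eq:D} gives $D_i(r_i)=W$.

\step{7}{With $w_j=w_{1j}$, the conclusions of Theorems \ref{thm:char} and \ref{thm:char2} hold.}

Consider a balanced instance. By Step 1 its outcome $\mathbf s$ is shared. Let $r_i$ be the quantity of tenant $i$ in any shared outcome, and let $q\succeq r_i$ attain $\bar P(r_i)$. Then
\[
v_i(s_i)-\bar P(s_i)\ \ge\ v_i(s_i)-P(s_i)\ \ge\ v_i(q)-P(q)\ \ge\ v_i(r_i)-\bar P(r_i).
\]
Adding $P(\delta)$ and using \eqref{eq:menu}, we obtain:
\begin{equation}\label{eq:own}
s_i\text{ is the $i$th coordinate of a maximizer of }\sum_jw_{ij}v_j(q_j)\text{ over shared outcomes }\mathbf q .
\end{equation}

It remains to show that these $N$ objectives are proportional. Suppose that $w_{ij}w_{jh}w_{hi}<1$ for distinct $i,j,h$. Then there are arbitrarily small positive rationals $e_i,e_j,e_h$ with
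\[
e_i>w_{ij}e_j,\qquad e_j>w_{jh}e_h,\qquad e_h>w_{hi}e_i .
\]
Choose integers $r_1,\dots,r_N$, as equal as possible, with sum $\delta-2\sigma$. Since $\delta\ge2N^2$, both $r_t$ and $r_t+\sigma$ lie in $R$ for every tenant $t$. Fix $x\in I_L$. Let every tenant $t$ offer $r_t$ at value $x$, and let each $t\in\{i,j,h\}$ also offer $r_t+\sigma$ at value $x+e_t$. This instance is balanced.

In a shared outcome, any two of the three tenants can obtain their higher value, but not all three. Since $e_i>w_{ij}e_j$, every maximizer in \eqref{eq:own} gives $i$ its higher value, and so the mechanism does too. The same applies to $j$ and $h$, a contradiction.

Hence $w_{ij}w_{jh}w_{hi}\ge1$. Applying this to the reversed cycle gives equality. It follows that $w_{ij}=w_j/w_i$, so every objective in \eqref{eq:own} is a positive multiple of $\sum_jw_jv_j(q_j)$.

For EDR, the shared outcomes are exactly the finite-cost solutions of \eqref{eq:weighted}. For auctions, an allocation that is not shared gives some tenant value zero. Compared with any shared outcome, it loses at least $\frac45L-\frac65\cdot\frac L2>0$ in weighted welfare. In both settings the maximizers over shared outcomes are therefore the optimal solutions named in the theorem.

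Finally, if all optimal solutions of \eqref{eq:weighted} have the same cost vector, then the feasible vector $\mathbf s$ has that cost vector too, and so it is optimal. \hfill$\square$

\subsection{Proof of Theorems \ref{thm:hard} and \ref{thm:hard2}}

Consider the following \emph{selection problem}. We are given $N\ge3$, nonempty sets $X_2,\dots,X_N$ of at most $k$ nonnegative integers each, and an integer $K$. We must decide whether $\sum_jz_j=K$ for some choice of $z_j\in X_j$. We may assume that $\sum_j\min X_j\le K\le\sum_j\max X_j$. Put
\[
H=1+K+\sum_j\max X_j,\qquad M=2NH,\qquad\delta=NM+K,\qquad L=1,\qquad\alpha=4N .
\]
Then $\delta\ge2N^2$, and $M+z\in R$ for every integer $0\le z<H$. We solve the selection problem with $O(N\log(NH))$ calls to the allocation rule of a truthful mechanism with ratio $1+1/(20N)$.

\step{1}{Measuring a threshold.}

Fix balanced bids of tenants $2,\dots,N$ with $\mathcal F(M)\ne\emptyset$. Let $x=3\sigma/2$, and let tenant 1 bid $\bid{M,x,T}$. The outcome is shared or $A_1$. By \eqref{eq:D}, it certifies either $T-x\le D_1(M)$ or $T-x\ge D_1(M)$. By \eqref{eq:menu}, we have $2<\sigma(x+D_1(M))<3N$. Bisection on $T$ therefore finds $D_1(M)$ to within $\eta$ using $O(\log(N/\eta))$ calls.

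\step{2}{Measuring the weights.}

For $j\ge2$, let $r_j=M+\max X_j$ for EDR and $r_j=M+\min X_j$ for auctions. Together with $r_1=M$, this vector is feasible. When each $j\ge2$ bids $\bid{r_j,x}$, the threshold $D_1(M)$ equals $W_0=x\sum_{j\ge2}w_j$. Replacing $x$ by $x+1/4$ in the bid of $j$ raises it by $w_j/4$.

We can thus compute rationals $\hat w_j$, each of $O(\log(NH))$ bits, with $|\hat w_j-w_j|\le1/(20H)$. They satisfy $\hat w_j\ge3/4$ and $|w_j/\hat w_j-1|\le1/(10H)$.

\step{3}{Solving the selection problem.}

Let $\theta=1/(4NH)$. Each tenant $j\ge2$ makes the offers
\[
\Big(M+z,\ \frac32+\frac{\theta z}{\hat w_j}\Big),\qquad z\in X_j .
\]
These bids are balanced, because $\theta z/\hat w_j<1/(3N)$. Amounts increase with quantities, so each offered quantity has the value stated in its offer. The maximum in \eqref{eq:menu} is attained at offered quantities, since any acceptable quantity can be lowered in the order $\succeq$ to an offered quantity of the same value.

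The vector $(M,M+z_2,\dots,M+z_N)$ is feasible exactly when $\sigma(\sum_jz_j-K)\le0$. Hence $\sigma(D_1(M)-W_0)/\theta$ is the optimum of $\sum_jz_jw_j/\hat w_j$ over feasible choices, where the optimum is a minimum for EDR and a maximum for auctions.

Let $z^*$ be the corresponding optimum of $\sum_jz_j$. For EDR it is the least attainable sum that is at least $K$, and for auctions it is the greatest attainable sum that is at most $K$. Since $\sum_jz_j<H$ for every choice,
\[
\Big|\frac{\sigma(D_1(M)-W_0)}{\theta}-z^*\Big|\le\frac1{10}.
\]
Measuring $D_1(M)$ and $W_0$ to within $\theta/10$ determines the integer $z^*$. The answer is yes exactly when $z^*=K$. Every call uses at most $\max(k,2)$ offers per tenant and numbers of $O(\log(NH))$ bits.

\step{4}{The three lower bounds.}

(a) Subset Sum on $\ell\ge2$ numbers is the selection problem with $N=\ell+1$, where each $X_j$ consists of $0$ and one input number. Here $k=2$. A truthful FPTAS, run with $\eps=1/(20N)$, would decide it in polynomial time.

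Now suppose that a polynomial-time truthful mechanism has ratio $1+N^{-\gamma}$ for every number $N$ of tenants. Add tenants with empty lists until there are at least $(20N)^{1/\gamma}$ in all, and ignore their allocations. For the original $N$ tenants, this gives a polynomial-time truthful mechanism with ratio $1+1/(20N)$. Again P${}={}$NP.

(b) We use a standard consequence of ETH: there is a constant $c>0$ such that Subset Sum on $\ell$ numbers cannot be decided in time $2^{c\ell}$ times a polynomial in the input length. It follows from the sparsification lemma \cite{IPZ} and the textbook reduction from 3-SAT, which produces a number of integers linear in the number of variables and clauses. The reduction in (a) has $1/\eps=20(\ell+1)$, so a running time of $2^{o(1/\eps)}\mathrm{poly}(n)$ would contradict this.

(c) Suppose that a scheme runs in time $f(1/\eps)\,n^{g(1/\eps)}$ with $g(t)=o(t)$. Fix $N\ge3$ so large that $g(20N)/(N-1)<c/2$ and $1/(N-1)<c/2$. Split the $\ell$ numbers into $N-1$ groups of size at most $\lceil\ell/(N-1)\rceil$, and let $X_2,\dots,X_N$ be the sets of subset sums of the groups. These sets can be built in time $2^{\ell/(N-1)}$ times a polynomial, and the length of each call obeys the same bound. Since $N$ is a constant, the reduction decides Subset Sum in time $2^{c\ell/2}$ times a polynomial. This contradicts ETH. \hfill$\square$

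\end{document}
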